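# Random planar maps are still frozen after $n^{5/4}$ edge flips

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Markov chain which repeatedly flips a random edge in a planar quadrangulation or triangulation with $n$ vertices. Its mixing time is known to be at least of order $n^{5/4}$, and this order was conjectured to be sharp. We show that it is not, even up to powers of $\log n$: the mixing and relaxation times are at least $n^{5/4}\exp(c\sqrt{\log n}/\log\log n)$. We also show that, at equilibrium, the macroscopic metric is unchanged after $n^{5/4}(\log n)^K$ flips, for every $K$. The proof uses the recursive decomposition of slices along hull boundaries. This decomposition provides cheap detours along geodesics at many scales, from which we build an approximation of the graph distance that reacts very weakly to flips.

## 1. Introduction

Edge flips have been used to sample random planar maps since the first simulations of two-dimensional gravity [12]. One erases an edge, redraws it in another position inside the face so created, and repeats. The basic question is how many flips a map of size $n$ needs in order to forget its initial state.

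For triangulations, Budzinski [6] proved that the mixing time is at least of order $n^{5/4}$. For quadrangulations, Caraceni and Stauffer [7] placed the relaxation time between the orders $n^{5/4}$ and $n^{11/2}$, using the radius of the map as a test function for the lower bound. To our knowledge, these lower bounds have not been improved.

Budzinski conjectured that $n^{5/4}$ is the true scale, beyond which the initial and final maps become independent Brownian spheres. The heuristic is natural. The distance between two vertices is of order $n^{1/4}$, so it is modified about once every $n^{3/4}$ flips. If it behaves like a random walk, it needs $n^{1/2}$ modifications to change macroscopically.

We disprove this conjecture. The heuristic misses the many paths which compete with a geodesic and take over when it lengthens. To exhibit them, we use the idea on which Guitter's computation of hull laws rests [10, 11]. Cutting a map along successive hull boundaries turns its generating function into the iterate of a single operator, and this iterate is explicit. At the critical weight, the operator describes a branching process, as in the earlier work of Krikun [13]. We read in this process the probability that a geodesic admits a cheap detour. We then average over detours to lower the influence of each edge, in the spirit of the averaging used in first-passage percolation in [3].

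Section 2 states the results. Section 3 explains the strategy for quadrangulations: we recall the hull decomposition (Sect. 3.1), state the geometric estimate that we need (Sect. 3.2), build the approximate distances (Sect. 3.3) and deduce the results (Sect. 3.4). The geometric estimate is proved in Section 4. Section 5 treats triangulations and Section 6 contains some final remarks. A bound on the volume of balls is proved in Appendix A.

## 2. Summary of the results

### 2.1. The flip dynamics

We consider two families of rooted planar maps with $n$ vertices: (i) quadrangulations, and (ii) triangulations, with loops and multiple edges allowed.

At each step an edge is chosen uniformly. If it separates two distinct faces, it is rotated by one corner inside their union, in a uniformly chosen direction. Otherwise it is a pendant edge. In case (ii) nothing then happens, and in case (i) its leaf is reattached to the other vertex of the face, as in [7]. The root follows the edge that carries it. The chain is symmetric, hence reversible for the uniform law. Our observables ignore the root, so the rooting convention plays no role.

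Flips preserve the vertex set. We label the vertices by $1,\dots,n$ uniformly at random and keep the labels during the evolution, which preserves reversibility. We denote by $(M_t)_{t\ge0}$ the stationary chain and by $d_t$ the graph distance in $M_t$. Besides reversibility, we use only two features of the dynamics:

- each edge is chosen with probability at most $1/n$;
- the endpoints of the erased edge are at distance at most $3$ after the flip.

Throughout, $n$ is large and $c,C$ are positive constants which may change from line to line. We set
$$\omega_n=\frac{\sqrt{\log n}}{\log\log n}.$$

### 2.2. Mixing and relaxation times

Let $t_{\rm rel}(n)$ be the inverse of the spectral gap and $t_{\rm mix}(n)$ the total variation mixing time, both for the unlabelled chain. Our first result is that, for both families,
$$\boxed{\ t_{\rm rel}(n)\ge n^{5/4}e^{c\,\omega_n},\qquad t_{\rm mix}(n)\ge n^{5/4}e^{c\,\omega_n}.\ }\tag{1}$$
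The factor $e^{c\,\omega_n}$ exceeds every power of $\log n$. It is however $n^{o(1)}$, and we do not determine the exponent of the mixing time.

### 2.3. Frozen distances

Our second result describes the stationary chain at any time $t_n\le n^{5/4}e^{o(\omega_n)}$. For both families and any fixed labels $x,y$, we have, in probability,
$$\boxed{\ \frac{d_{t_n}(x,y)-d_0(x,y)}{n^{1/4}}\to0,\qquad \frac{d_{\rm GH}(M_0,M_{t_n})}{n^{1/4}}\to0,\ }\tag{2}$$
where $d_{\rm GH}$ is the Gromov–Hausdorff distance. In particular, for $t_n=n^{5/4}(\log n)^K$, the two rescaled maps converge to *the same* Brownian sphere.

## 3. Derivation of the results: the strategy

We work with quadrangulations until Section 5. An event has *overwhelming probability* if it fails with probability $O(n^{-K})$ for every $K$.

### 3.1. Hull boundaries as a branching process

We recall the decomposition of [10] and [11, Sect. 3.1]. Take two vertices $x,y$ at distance $k\ge3$, and an edge from $x$ towards $y$. Cutting along the leftmost geodesic which starts with this edge gives a *slice* of height $k$ with apex $y$. This operation is bijective.

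For $2\le d\le k$, the hull boundary at distance $d$ crosses the slice and visits alternately vertices at distances $d-1$ and $d$ from $y$. Leftmost geodesics cut the hull into sub-slices of height at least $2$, one for every two edges of this boundary. Each sub-slice consists of a *piece*, lying between two consecutive hull boundaries, and of a sequence of arbitrary slices, its *children*. The piece determines the number of children.

Give weight $1/12$ to each face. Slices of height at least $2$ then have total weight $2/3$. If $\mathcal K(T)$ counts pieces with weight $T$ per child, its iterates are [11, Sect. 4.1]
$$\mathcal K^{\circ j}(T)=\frac23\,\frac{(2j+Y)^2-25}{(2j+Y)^2-1},\qquad Y=\sqrt{\frac{50-3T}{2-3T}}.\tag{3}$$
A slice drawn proportionally to its weight is therefore a Galton–Watson tree decorated by independent pieces, with offspring generating function $\frac32\mathcal K(\frac23\,\cdot)$.

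The sub-slices based on the boundary at distance $k-m$ are called the *individuals* of generation $m$, for $0\le m\le h=k-2$. Let $Z_m$ be their number, so that $1\le Z_m\le4n$. Let $S_m(p)$ be the total number of children of the first $p$ of them. We shall use four properties.

**(H1) Geometry.** We have $h\le d(x,y)$, and there are vertices $v(m,p)$, for $0\le m\le h$ and $0\le p\le Z_m$, such that
$$d(x,v(0,0))\le1,\qquad d(v(h,0),y)\le1,\qquad d(v(m,p-1),v(m,p))\le2 .$$
Moreover $v(m,p)$ is adjacent to $v(m+1,S_m(p))$ for $m<h$.

Indeed, take the successive vertices at distance $k-m-1$ from $y$ on the $m$-th boundary. They lie on the geodesics which separate the sub-slices.

**(H2) Comparison with independent pieces.** In a uniform map with $n$ vertices, the probability of seeing given values of $h,Z_0$ and given pieces in the generations $m<h$ is at most $n^C$ times the product of the probabilities of these pieces.

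This holds because the number of rooted quadrangulations is of order $12^nn^{-5/2}$, and re-rooting costs a polynomial factor.

**(H3) Lifetimes.** The *lifetime* $H$ of an individual is the least $j$ such that it has no descendant $j$ generations later. For independent pieces, $\pi(j)=P(H>j)$ satisfies
$$c\le j^2\pi(j)\le C,\qquad \pi(2j)-\pi(3j)\ge c\,j^{-2}\qquad(j\ge1).$$

Indeed, (3) at $T=0$ gives $\pi(j)=6/((j+2)(j+3))$.

**(H4) Fat individuals.** The *region* of an individual is formed by its piece and those of its descendants. If neither of two distinct individuals descends from the other, their regions share no inner vertex. Call the $p$-th individual of generation $m$ *$\rho$-fat* if $H\le A\rho$ and its region has at least $\rho^4$ inner vertices within distance $A\rho$ of $v(m,p-1)$, measured in the region. For a suitable integer constant $A$ and all large integers $\rho$, this has probability at least $c\rho^{-2}$ for independent pieces.

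Indeed, the region is a slice, and it has $N$ faces with probability of order $N^{-3/2}$. Given $N$, all its vertices are within distance $CN^{1/4}$ of the apex with probability at least $1/2$, by tightness of the rescaled radius of uniform quadrangulations [8]. On this event its boundary has $O(N^{1/4})$ vertices. It remains to sum over $2\rho^4\le N\le3\rho^4$.

We also need two facts on the whole map.

**(V)** With overwhelming probability, every ball of radius $r\ge1$ contains at most $r^4\log^2n$ vertices. This is proved in Appendix A.

**(B)** With distances divided by $n^{1/4}$, the uniform map converges in law to a constant multiple of the Brownian sphere, jointly with any fixed number of uniform vertices. These vertices converge to independent samples from the volume measure, which has full support. See [14, 15, 17], and [14, 9] for triangulations.

### 3.2. Spread chains

Let $J$ be the power of two in $[\sqrt{\log n},2\sqrt{\log n})$, and set
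$$s=\lceil C_1\log\log n\rceil,\qquad \varepsilon=\frac{10s}{J},\qquad \Gamma=8^{Js}.$$
The constant $C_1$ is fixed in Section 4.4. Note that $\varepsilon$ is of order $1/\omega_n$.

A *chain* from $x$ to $y$ is any sequence of vertices $x=z_0,z_1,\dots,z_q=y$. For a finitely supported probability law $\mu$ on chains, let $\nu(z)$ be the expected number of indices $j\ge1$ with $z_j=z$. The *congestion* of $\mu$ at scale $r$ is
$$\mathcal C_r(\mu)=\sum_z(\nu(z)-\tau_r)_+,\qquad \tau_r=\frac1{r^4\log^3n}.$$
It depends only on vertex labels, so flips do not affect it.

The following estimate is proved in Section 4.

**(S)** *With overwhelming probability, the following holds for all vertices $x,y$ and all powers of two $r\in[\log^5n,n]$. There is a law $\mu$ on chains from $x$ to $y$ such that every chain in its support satisfies*
$$d(z_{j-1},z_j)\le(1+\varepsilon)r\ \text{ for all }j,\qquad q\le(1+\varepsilon)\frac{d(x,y)}r+2\Gamma,$$
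*and such that*
$$\mathcal C_r(\mu)\le\varepsilon\,\frac{d(x,y)}r+2\Gamma .$$

We call a map *good* if it satisfies the conclusions of (S) and (V).

### 3.3. Approximate distances

Let $\delta=10^{-6}$, let $r_0$ be the least power of two above $\log^5n$, and set
$$r_i=\Gamma^{2i}r_0,\qquad I=\Big\lfloor\frac{\delta}{10\varepsilon}\Big\rfloor .$$
Then $I\ge c\,\omega_n$. Also $\Gamma^{2I}\le8^{\delta J^2/50}\le n^\delta$, so that $r_I\le n^{1/8}$.

We use the nondecreasing, $3$-Lipschitz function
$$\psi_r(u)=\max(r,\ u,\ 3u-4r).$$
It equals $u$ on $[r,2r]$ and penalizes both shorter and longer steps. On any map, define $F_0=d$ and
$$F_{i+1}(x,y)=\min_\mu\Big\{E_\mu\sum_{j=1}^q\psi_{r_i}\big(F_i(z_{j-1},z_j)\big)+r_i\,\mathcal C_{r_i}(\mu)\Big\},\tag{4}$$
where $\mu$ runs over laws on chains from $x$ to $y$. Erasing loops increases neither term, so the minimum is attained.

**Accuracy.** Write $d=d(x,y)$. On a good map and for $i\le I$, we have
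$$d\le F_i(x,y)\le(1+10i\varepsilon)\,d+\varepsilon r_i.\tag{5}$$
The lower bound follows by induction from $\psi_r(u)\ge u$. For the upper bound, assume it at a rank $i<I$ and insert in (4) the law given by (S) with $r=r_i$. Each step costs at most $(1+10i\varepsilon+3\varepsilon)r$, which is less than $\frac32r$. Hence
$$F_{i+1}(x,y)\le(1+10i\varepsilon+3\varepsilon)(1+\varepsilon)d+\varepsilon d+5\Gamma r ,$$
which implies (5) at rank $i+1$.

**Optimal chains.** Fix a good map, a rank $i<I$ and an optimal $\mu$ in (4), and write $r=r_i$. The first term of (4) is at least $d$, and also at least $rE_\mu q$. By (5),
$$r\,\mathcal C_r(\mu)\le\delta(d+r_{i+1}),\qquad r\,E_\mu q\le2(d+r_{i+1}).\tag{6}$$

Moreover, every chain in the support of $\mu$ satisfies, for $j<l$,
$$\sum_{a=j+1}^{l}\psi_r\big(F_i(z_{a-1},z_a)\big)\le\tfrac52\big(d(z_j,z_l)+r\big).\tag{7}$$
To see this, replace this portion of the chain by at most $d(z_j,z_l)/r+1$ steps of length at most $r$ along a geodesic. Per unit of probability, each new step costs at most $\frac32r$ in the first term of (4) and at most $r$ in the second. If (7) failed, the replacement would lower the minimum.

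Since $\psi_r(u)\ge3u-4r$ and $\psi_r(u)\ge\max(r,u)$, we deduce from (7) that
$$d(z_{j-1},z_j)\le13r,\qquad l-j\le\tfrac52\Big(\frac{d(z_j,z_l)}r+1\Big),\qquad d(x,z_j)\le\tfrac52(d+r).\tag{8}$$

**Effect of a flip.** We now prove the central estimate.

*Let $M$ be good and $i\le I$. For all $x,y$ there is a function $g_i^{xy}\ge0$ on the edges of $M$, supported on edges whose endpoints are within distance $3d+r_i$ of $x$, such that*
$$F_i^{M'}(x,y)-F_i^{M}(x,y)\le g_i^{xy}(e),\qquad \sum_e g_i^{xy}(e)^2\le D_i\,(d+r_i),\qquad D_i=4\cdot2^{-i}.\tag{9}$$
*Here $M'$ is any map obtained by flipping $e$. It need not be good.*

For $i=0$, take twice the indicator function of a geodesic.

Assume the statement at rank $i$. Let $\mu$ be optimal for $F_{i+1}^M(x,y)$, and write $g^{(j)}=g_i^{z_{j-1}z_j}$. We may use the same $\mu$ in $M'$, with the same congestion. The first inequality in (9) therefore holds with
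$$g_{i+1}^{xy}=3\,E_\mu\sum_jg^{(j)}.$$
By (8), $g^{(j)}$ is supported within distance $40r$ of $z_{j-1}$, and $\sum_eg^{(j)}(e)^2\le14rD_i$. The last bound in (8) then gives the support condition at rank $i+1$. The middle bound shows that, along a given chain, an edge belongs to the support of at most $203$ of the functions $g^{(j)}$.

Put $\theta(z)=(\nu(z)-\tau_r)_+/\nu(z)\in[0,1]$, and write $g_{i+1}^{xy}=3(g'+g'')$ with
$$g'=E_\mu\sum_j\theta(z_j)g^{(j)},\qquad g''=E_\mu\sum_j(1-\theta(z_j))g^{(j)}.$$
For the congested part $g'$, the Jensen and Cauchy–Schwarz inequalities and (6) give
$$\sum_eg'(e)^2\le203\cdot14rD_i\;E_\mu\sum_j\theta(z_j)=2842\,D_i\,r\,\mathcal C_r(\mu)\le2842\,\delta\,D_i(d+r_{i+1}).$$
Only the points $z_j$ in the ball $B$ of radius $53r$ around an endpoint of $e$ contribute to $g''(e)$. By Cauchy–Schwarz and (V),
$$g''(e)^2\le\Big(\sum_{z\in B}\min(\nu(z),\tau_r)\Big)E_\mu\sum_jg^{(j)}(e)^2\le\frac{53^4}{\log n}\,E_\mu\sum_jg^{(j)}(e)^2 .$$
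Summing over $e$ and using (6) again, we obtain
$$\sum_eg_{i+1}^{xy}(e)^2\le18\Big(2842\,\delta+\frac{28\cdot53^4}{\log n}\Big)D_i(d+r_{i+1})\le\tfrac12D_i(d+r_{i+1}).$$
This proves (9).

### 3.4. Back to the dynamics

For fixed labels $x,y$, let $f_i^{xy}=\min(F_i(x,y),\,n^{1/4}\log n)$. This quantity cannot increase in one step if $d(x,y)\ge n^{1/4}\log n$. By reversibility, its mean squared increment is twice the mean square of the positive part of the increment. Maps which are not good contribute negligibly, so (9) gives
$$E\big[(f_i^{xy}(M_1)-f_i^{xy}(M_0))^2\big]\le C\,2^{-i}n^{-3/4}\log n\qquad(i\le I).\tag{10}$$

**Proof of (1).** The average $G=n^{-2}\sum_{x,y}f_I^{xy}$ does not depend on the labels. By convexity, it satisfies (10) with $i=I$.

Let $\bar d_n$ be the mean distance between two vertices of the map. By (5) and (B), we have $\bar d_n\le G\le2\bar d_n+n^{1/8}$ with probability tending to $1$. Moreover $n^{-1/4}\bar d_n$ converges in law to a variable $\bar d>0$.

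This variable takes arbitrarily small values with positive probability. Indeed, the diameter of the Brownian sphere is at most twice the range of its label process, which is a continuous centered Gaussian process given the underlying tree. We may thus choose $u$ with $P(\bar d<u)>0$ and $P(\bar d>4u)>0$. It follows that $\operatorname{Var}G\ge c\,n^{1/2}$.

The variational formula for the spectral gap now gives
$$t_{\rm rel}\ge\frac{2\operatorname{Var}G}{E[(G(M_1)-G(M_0))^2]}\ge\frac{c\,2^In^{5/4}}{\log n}.$$
Since $I\ge c\,\omega_n$ and $t_{\rm mix}\ge(t_{\rm rel}-1)\log2$ [16, Chap. 12], this proves (1).

**Proof of (2).** For any real function $f$ of a stationary reversible chain,
$$E[(f(M_t)-f(M_0))^2]\le t\,E[(f(M_1)-f(M_0))^2].$$
This inequality, due to Ball [2], follows from the spectral theorem and from $1-\lambda^t\le t(1-\lambda)$ on $[-1,1]$.

Choose $i=o(\omega_n)$ such that $2^i\ge\max(1,t_nn^{-5/4})\log^2n$. By (10),
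$$E\big[(f_i^{xy}(M_{t_n})-f_i^{xy}(M_0))^2\big]\le C\,\frac{n^{1/2}}{\log n}.$$
Since $i\varepsilon\to0$, (5) and (B) show that $f_i^{xy}-d(x,y)=o(n^{1/4})$ in probability, at both times. This gives the first limit in (2).

Fix $\eta>0$. By (B), for $K$ large enough, the vertices $1,\dots,K$ are $\eta n^{1/4}$-dense in both maps with probability at least $1-\eta$. Their mutual distances in the two maps agree up to $o(n^{1/4})$. This gives the second limit.

## 4. Derivation of the results: explicit estimates

It remains to prove (S). We use only (H1)–(H4).

We first work with an infinite array of independent pieces, indexed by individuals $(m,p)$ with $m\ge0$ and $p\ge1$. The functions $S_m$ are defined as before. A *line* is a sequence of nonnegative integers satisfying $\ell(m+1)=S_m(\ell(m))$ from some generation on. Lines keep their order and stay together once they meet. The individual $(m,p)$ has a left line started at $p-1$ and a right line started at $p$, and these merge after exactly $H$ generations. Inside a map, lines are paths, by (H1).

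If $\ell$ starts at a deterministic position, then $\ell(m)$ depends only on earlier generations. The pieces of the individuals $(m,\ell(m)+p)$, $p\ge1$, therefore form again an array of independent pieces.

### 4.1. The probability of a detour

Fix such a line $\ell$, an integer $k\ge1$ and a *window* of generations $[m_0,m_0+L)$ with $L=Jk$. For $m=m_0+jk$ with $0\le j\le J/4$, let $u_m$ be the first individual to the right of $\ell$ in generation $m$ whose lifetime exceeds $k$. Let
$$\mathcal E_m=\{L/2<H(u_m)\le3L/4\}.$$
We say that $\ell$ has a *detour* in the window if some $\mathcal E_m$ occurs. This depends only on the pieces to the right of $\ell$ in the generations of the window.

On $\mathcal E_m$, let $\ell'$ be the right line of $u_m$. It differs from $\ell$ throughout the second quarter $[m_0+L/4,m_0+L/2]$ of the window, and it has merged with $\ell$ by generation $m_0+L$.

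The left line of $u_m$ merges with $\ell$ within $k$ generations. One can therefore *jump* from $\ell(m)$ to $\ell'(m)$ by following $\ell$ for $k$ steps, coming back along this left line and crossing $u_m$. This is the move used by Krikun to build short separating cycles [13]. Its length is at most $2k+2$, and we assign it the *price* $4k=4L/J$.

We claim that, uniformly in $k$,
$$P(\ell\text{ has a detour in the window})\ge c/J.\tag{11}$$
First, (H3) gives
$$P(\mathcal E_m)=\frac{\pi(L/2)-\pi(3L/4)}{\pi(k)}\ge cJ^{-2}.$$
Next, let $m'=m+jk$ be a later trial time. On $\mathcal E_m$, the individuals between $\ell$ and $u_m$ have no descendant in generation $m'$, while $u_m$ has one in generation $m'+k$. Hence $u_{m'}$ is the first descendant of $u_m$ in generation $m'$ whose lifetime exceeds $k$. The tree of $u_m$ is conditioned only on $H>k$, so
$$P(\mathcal E_m\cap\mathcal E_{m'})\le\frac{\pi((j+1)k)}{\pi(k)}\cdot\frac{\pi(L/2)}{\pi(k)}\le\frac{C}{j^2J^2}.$$
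The number $N$ of events which occur thus satisfies $EN\ge c/J$ and $EN^2\le C\,EN$. The inequality $P(N>0)\ge(EN)^2/EN^2$ gives (11).

### 4.2. Covering a line by detours

A detour is unlikely at a given scale, but $J$ scales are enough to compensate. Take a block of $8^Jw$ consecutive generations, with $w$ a power of two. For each $0\le j<J$, partition it into windows of length $J2^jw$. These partitions are nested. We claim that, for a constant $\kappa>0$ independent of $J$ and $w$,
$$P\big(\text{the windows with a detour cover less than a fraction }\kappa\text{ of the block}\big)\le e^{-c\,2^J}.\tag{12}$$

Pick a uniform generation in one of the largest windows. Let $\chi_j$ indicate a detour in the window of rank $j$ which contains it, and put $Y_j=\chi_j/E\chi_j-1$. By (11), $EY_j^2\le CJ$.

For $j'<j$, a window of rank $j$ contains $2^{j-j'}$ windows of rank $j'$, whose detour events are independent. Averaging over them and applying Cauchy–Schwarz gives
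$$|E\,Y_jY_{j'}|\le CJ\,2^{-(j-j')/2}.$$
The variable $\sum_j\chi_j/E\chi_j$ therefore has mean $J$ and variance at most $CJ^2$. It is positive with probability at least some constant $2\kappa$.

The covered fraction of a largest window thus has mean at least $2\kappa$. The block contains at least $2^J$ such windows, and their covered fractions are independent. Hoeffding's inequality gives (12).

### 4.3. Fat individuals along a line

Let $r\ge\log^5n$ and $\rho=\lfloor r/\log^4n\rfloor$, and start a line $\ell$ in generation $m$. In each generation $m+jA\rho$ with $0\le j<\log^2n$, inspect the first $\rho^2$ individuals to the right of $\ell$. Call the trial successful if they all have lifetime at most $A\rho$ and one of them is $\rho$-fat.

By (H3) and (H4), a trial succeeds with probability at least $c$. Different trials involve disjoint sets of generations, so
$$P(\text{no trial succeeds})\le e^{-c\log^2n}.\tag{13}$$
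After a success, both lines of the fat individual merge with $\ell$ before generation $m+r$. In a map, this individual provides at least $\rho^4$ inner vertices within distance $2A\rho\log^2n\le r/\log n$ of $v(m,\ell(m))$. We use the first fat individual of the first successful trial, and call these vertices the *cloud* of $\ell$ at generation $m$.

Call the array *regular* if the events in (12) and (13) occur for no starting point $(m,p)$ with $m,p\le4n$, and for no powers of two $w\le n$ and $r\in[\log^5n,n]$. Since $2^J\ge2^{\sqrt{\log n}}$, the array is regular with overwhelming probability.

For given $h$ and $Z_0$, different configurations of pieces in the generations $m<h$ correspond to disjoint events for the array. We sum (H2) over the configurations which have no regular extension, then over $h,Z_0,x,y$. This shows that, with overwhelming probability, *the pieces associated with every pair $x,y$ extend to a regular array*. We assume this from now on. All remaining randomness is auxiliary.

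### 4.4. Construction of the spread chains

Fix $x,y$ and $r$. If $d(x,y)\le r\Gamma+2$, a subdivided geodesic satisfies (S). Otherwise $h\ge r\Gamma$.

Call a line *admissible* if it has merged with the zero line by generation $h$. Since $m\mapsto Z_m$ is a line and $Z_h\ge1$, an admissible line stays strictly below $Z_m$, and so lies in the map. Its detours in windows contained in $[0,h)$ are again admissible. All the jumps and clouds used below therefore exist in the map.

**Random routes.** For $0\le a\le s$, an *$a$-block* is an interval $[jw_a,(j+1)w_a)$ contained in $[0,h)$, where $w_a=8^{Ja}r$. For an $a$-block $B$ and an admissible line $\ell$, we define a random route across $B$ which starts and ends on $\ell$.

For $a=0$, the route follows $\ell$. For $a\ge1$, apply Section 4.2 with $w=w_{a-1}$. The maximal windows with a detour are disjoint and cover at least a fraction $\kappa$ of $B$. Toss one fair coin. On tails, follow $\ell$. On heads, take one detour in each maximal window.

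Jumps occur at multiples of $w_{a-1}$, so this assigns a line to each $(a-1)$-block of $B$. In each such block, replace the line by its random route of rank $a-1$, using fresh coins.

By induction, all the lines used have merged with $\ell$ at the end of $B$. Also, the total price of the jumps is at most $4a|B|/J$.

**Collisions.** For a $0$-block $\beta\subset B$, let $X_\beta$ be the position, at the end of $\beta$, of the line followed in $\beta$. Let $X'_\beta$ be the same quantity for an independent route. Define $Q_a$ as the maximum, over $B$ and $\ell$, of the average over $\beta$ of $P(X_\beta=X'_\beta)$. We claim that
$$Q_a\le(1-\kappa/8)\,Q_{a-1}.\tag{14}$$

Condition on the two first coins. In any $(a-1)$-block, the average collision probability is at most $Q_{a-1}$. This holds even if the two assigned lines differ, because $\sum p\,p'\le\frac12(\sum p^2+\sum p'^2)$ for probability vectors $p,p'$.

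Suppose now that the coins differ, and consider an $(a-1)$-block in the second quarter of a maximal window. At its end, the lines used by the two routes have merged with two distinct lines. No collision is therefore possible in this block. Such blocks fill at least a fraction $\kappa/4$ of $B$, and the coins differ with probability $1/2$. This proves (14).

We fix $C_1$ large enough that $Q_s\le(1-\kappa/8)^s\le(\log n)^{-21}$.

**The chain.** Concatenate the routes of the zero line in all the $s$-blocks. In each of their $0$-blocks $\beta$, choose a *main point* uniformly in the cloud, at the start of $\beta$, of the line followed in $\beta$. There are at most $h/r$ main points.

Let $b_\beta$ be the total price of the jumps at the start of $\beta$. The main point of $\beta$ is within distance $r+2r/\log n+b_\beta$ of the preceding one, or of $x$ for the first block. If $b_\beta=0$, this is at most $(1+\varepsilon)r$. Otherwise $b_\beta\ge4r$, and we insert at most $2b_\beta/r$ *extra points* along a geodesic to obtain steps of length at most $r$.

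The last main point is within distance $(\Gamma+2)r$ of $y$. We reach $y$ with at most $\Gamma+2$ further extra points, $y$ included. The total number of extra points is therefore at most
$$\frac{8s}J\,\frac hr+2\Gamma.\tag{15}$$
This gives the bounds on the steps and on $q$ in (S).

**Congestion.** Clouds associated with different pairs $(\beta,X_\beta)$ are disjoint. For different blocks, the descent of the earlier fat individual dies out within its own block. For the same block, if one fat individual were equal to or descended from the other, their lines would end at the same position. In both cases (H4) applies.

Let $\nu_0$ be the contribution of the main points to $\nu$. The clouds associated with a pair $(\beta,X)$ receive total mass $P(X_\beta=X)$, and each of their vertices receives at most $\rho^{-4}P(X_\beta=X)$. Hence
$$\sum_z\nu_0(z)^2\le\rho^{-4}\sum_\beta\sum_XP(X_\beta=X)^2\le\rho^{-4}\,\frac hr\,Q_s .$$
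Since $(u-\tau)_+\le u^2/\tau$ and $\rho^{-4}/\tau_r\le2\log^{19}n$, we obtain
$$\sum_z(\nu_0(z)-\tau_r)_+\le\frac{2}{\log^2n}\,\frac hr .$$
The extra points add at most the quantity (15) to the congestion. As $h\le d(x,y)$ and $\varepsilon=10s/J$, this proves (S). The results (1) and (2) follow for quadrangulations.

## 5. Other families of maps: triangulations

The argument used only (H1)–(H4), (V) and (B). Property (B) is known for triangulations and (V) is covered by Appendix A. We check the other four with Krikun's decomposition [13], in the form given by Curien and Le Gall [9, Sect. 2].

Open an edge at $y$ into a double edge and insert between its two copies a loop at $y$, regarded as a boundary. This does not change distances. Take the hull of radius $h=d(x,y)-1$ around $y$, relative to $x$.

The individuals of generation $m$ are the edges of the hull boundary at distance $h-m$. In particular $Z_h=1$. Each individual of a generation $m<h$ carries a triangle whose third vertex lies on the next boundary. Its children are the edges between this vertex and the third vertex of the preceding triangle. If there are $j$ children, the space between the two triangles is a *slot*, filled by an arbitrary triangulation of the $(j+2)$-gon. The forest and the fillings encode the hull bijectively.

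A piece is now a triangle together with its slot. The inner vertices of a region are taken to be those of its slots. The vertex $x$ has a neighbor on the outer boundary, which we choose as $v(0,0)$. Then (H1) holds.

Put $\zeta=(12\sqrt3)^{-1}$. By [9], giving weight $12^{1-j}\zeta^{1+N}$ to a piece with $j$ children and $N$ inner vertices defines a probability law. Its offspring probabilities are of order $j^{-5/2}$, and their generating function $\varphi$ satisfies
$$\varphi^{\circ k}(u)=1-\Big(k+\frac1{\sqrt{1-u}}\Big)^{-2}.\tag{16}$$
Thus $\pi(k)=(k+1)^{-2}$, which gives (H3).

For a hull with $n'$ vertices, the product of the probabilities of its pieces is $12^{Z_0-1}\zeta^{n'-1}$. Its complement is a triangulation of the $Z_0$-gon. With weight $\zeta$ per inner vertex, such triangulations have total weight at most $C\,12^{Z_0}$, because the offspring probabilities are at most $1$. The number of rooted triangulations with $n$ vertices is of order $\zeta^{-n}n^{-5/2}$, and the choices of $x$ and of the root cost a polynomial factor. This gives (H2).

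For (H4), *mark* an individual if it has between $\rho^2$ and $2\rho^2$ children, and its slot has at least $\rho^4$ inner vertices and diameter at most $C\rho$. Given its perimeter $p$, a slot is a critical Boltzmann triangulation of a polygon. With distances scaled by $p^{-1/2}$ and volume by $p^{-2}$, it converges, up to constants, to the free Brownian disk [1]. This disk is compact and its area has unbounded support. For $C$ large, an individual is therefore marked with probability at least $c\rho^{-3}$.

Let $\gamma$ be the probability that a tree contains a mark, and let $\xi$ be the number of children of its root. Decomposing at the root gives
$$\varphi(1-\gamma)-(1-\gamma)=E\big[(1-\gamma)^\xi;\ \text{root marked}\big]\ge c\rho^{-3}(1-\gamma)^{2\rho^2}.$$
By (16), the left side is at most $2\gamma^{3/2}$. Hence $\gamma\ge c\rho^{-2}$.

Subtracting $\pi(A'\rho)$ for a large integer $A'$, we see that, with probability at least $c\rho^{-2}$, the tree has a mark and has lifetime at most $A'\rho$. All the lines of its region then merge within $A'\rho$ generations. The marked slot is thus within distance $(2A'+C)\rho$ of the left endpoint of the root individual. This gives (H4), and completes the proof of (1) and (2) for triangulations.

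## 6. Conclusion

We have shown that $n^{5/4}$ flips, even multiplied by any power of $\log n$, do not alter the macroscopic geometry of a uniform quadrangulation or triangulation. The mechanism comes from the inverse-square lifetime law of the hull recursion. It makes detours of relative cost $1/J$ appear with probability at least of order $1/J$ per scale.

The size of the correction in (1) reflects a limitation of our method. Each rank of (4) halves the bound on the squared influence of flips, but adds a relative error of order $\varepsilon$. We simply sum these errors, and must stop after about $1/\varepsilon$ ranks. Going further by this route would require showing that $F_i$ stays close to a deterministic multiple of the graph distance. We expect that the exponent of the mixing time is strictly larger than $5/4$, but we have not proved it.

## Appendix A. The volume of balls

We prove (V). Give weight $g$ to each face, and weight $\lambda_k$ to each vertex at distance $k\ge1$ from the origin of the root edge. By the encoding of maps by labelled trees or slices [4, 5, 8], the total weight of rooted maps whose root is not a loop is at most $R_1$. Here $(R_k)$ is the least nonnegative solution, with $R_0=0$, of
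$$\text{(i)}\quad R_k=\lambda_k+gR_k(R_{k-1}+R_k+R_{k+1}),$$
$$\text{(ii)}\quad R_k=\lambda_k+gR_k(U_{k-1}+U_k),\qquad U_k=g(U_k^2+R_k+R_{k+1}).$$

Set $g=1/12$ and $R_k=2X_k$ in case (i). Set $g^2=\zeta$ and $R_k=\sqrt3X_k$ in case (ii). After eliminating $U_k$, both systems read $X_k=\lambda_k\Phi(X_{k-1},X_k,X_{k+1})$, with
$$\text{(i)}\quad\Phi(a,b,a')=\frac3{6-a-b-a'},\qquad\text{(ii)}\quad\Phi(a,b,a')=\frac2{\sqrt{3-a-b}+\sqrt{3-b-a'}}.$$
In both cases $\Phi$ is a power series with nonnegative coefficients, its coefficient of $b^2$ is positive, and $\Phi(1,1,1)=1$. For $\lambda_k\equiv1$, substitution verifies the solutions
$$\text{(i)}\quad x_k=1-\frac2{(k+1)(k+2)},\qquad\text{(ii)}\quad x_k=1-\frac1{(k+1)^2}.$$

Let $y_k=(1+x_k)/2$. Every monomial is convex along the segment from $(x_{k-1},x_k,x_{k+1})$ to $(1,1,1)$, being a product of nonnegative increasing affine functions. The monomial $b^2$ has midpoint deficit $(1-x_k)^2/4$. Hence
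$$\Phi(y_{k-1},y_k,y_{k+1})\le y_k-ck^{-4}\le e^{-ck^{-4}}y_k .$$
For $\lambda_k=e^{ck^{-4}}$, the iteration of the system started from $0$ therefore stays below $(y_k)$. In particular $R_1\le2$.

Maps with $n$ vertices have total critical weight of order $n^{-5/2}$, and every vertex is incident to an edge which is not a loop. Re-rooting thus gives, for the uniform map,
$$E\sum_z\exp\Big(c\sum_{v\ne z}d(z,v)^{-4}\Big)\le n^C .$$
By Markov's inequality, with overwhelming probability, $\sum_{v\ne z}d(z,v)^{-4}\le\frac12\log^2n$ for every $z$. This implies (V).
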